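\documentclass[reqno,a4paper]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Theorem]{Remark}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\pr}{pr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcH}{\mathcal{H}}

\begin{document}

\title{Module categories, quantum affine algebras and Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U_q(\hat{\mathfrak g})$ be a quantum affine algebra, and let $\mcB$ be a Euclidean building with the same Weyl group whose panels of type $i$ have $q_i^{-2}+1$ chambers. Such buildings exist in every affine type when $q^{-2}$ is a prime power. We prove that the lattice points of $\mcB$, at any positive level, label the simple objects of a module category over the finite-dimensional $U_q(\hat{\mathfrak g})$-modules. On $*$-representations it is a module C$^*$-category. For a split simply laced group over a local field, this gives an exact faithful tensor functor which sends minuscule modules to Hecke correspondences. In type A we compute the resulting solution of the Yang--Baxter equation, and we obtain complex fiber functors from triangle presentations.
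\end{abstract}

\maketitle

\section*{Introduction}

A homogeneous space of a quantum group is described by a \emph{module category} over its representations. For quantum $SU(2)$ these categories are classified by weighted graphs \cite{EO,DY}, and most of them have no classical limit. In higher rank, attention has centered on deformations of classical spaces. De Commer, Neshveyev, Tuset and Yamashita \cite{DNTY1} attach three module C$^*$-categories to a compact symmetric pair, and they compare two of them in the formal setting in \cite{DNTY2}. Flag manifolds are treated by Hoshino \cite{Ho}. One would like to know what takes the place of graphs in higher rank.

\emph{Buildings} are the natural candidates. Their relation to webs is explained in \cite{FKK}. Vaes and Valvekens \cite{VV} constructed quantum groups with property (T) from buildings of type $\tilde A_2$. Inspired by this, Jones \cite{Jo} obtained fiber functors on $SL_N$-webs from groups acting simply transitively on the vertices of a building of type $\tilde A_{N-1}$. McGovern \cite{Mc} extended his construction to module categories on all locally finite buildings of this type, and expected analogues in other types. These results need a coefficient field whose characteristic divides $Q-1$, where $Q$ is the order of the building. Both authors point out that the web relations fail in characteristic zero.

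\smallskip
The aim of this paper is to show that Euclidean buildings do give module categories over $\C$, in all types. The category which acts is that of finite-dimensional modules over the \emph{quantum affine algebra} at $q=Q^{-1/2}$ (Theorem \ref{thm:main}). The action is unitary on $*$-representations and commutes with the type preserving automorphisms of the building. No group is needed for the construction, so exotic buildings are allowed.

For a split simply laced group over a local field we obtain a tensor functor from $U_q(\hat{\mathfrak g})$-modules to equivariant vector bundles on pairs of special vertices, with the convolution product. It lifts the minuscule Hecke operators. Hence the commutativity of these operators is realized by trigonometric $R$-matrices. For $GL_N$ the resulting operator acts on chains of lattices $L_0\supset L_1\supset L_2$ with simple quotients, and equals
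\[
\check R(u)=1+(u-1)\Pi+\frac{u(u-1)}{Q-u}M .
\]
Here $\Pi$ projects onto the chains with $L_0/L_2$ semisimple, and $M$ sums such a chain over all choices of $L_1$. Passing to quotients by cocompact lattices gives module categories with finitely many simple objects in all types. The groups considered by Jones give fiber functors.

For a tree, the operator above has the form of Di Francesco's Fuss--Catalan solution \cite{DF}. The recursion which governs our multiplicities is the straightening rule for Hall--Littlewood functions, which also underlies Korff's deformed Verlinde algebra \cite{Ko}. A different link between quantum affine algebras and $p$-adic groups, through metaplectic Whittaker functions, is due to Brubaker, Buciumas and Bump \cite{BBB}. We do not construct twist-braidings, and we do not address the comparison conjecture of \cite{DNTY1}.

The proof uses no presentation of the acting category. We place a weight decomposition at every chamber and glue these along panels by a single rank one condition. We then show that such data are freely determined by their dominant part. The main difficulty lies in rank two. There we first solve the gluing problem linearly, and then obtain unitarity by comparing traces.

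\smallskip
The paper is organized as follows. Section \ref{sec:prelim} fixes notation. Section \ref{sec:systems} introduces the objects of our categories. In Section \ref{sec:main} we state the main theorem and reduce it to an extension problem on finite buildings. This problem is solved in Sections \ref{sec:one}--\ref{sec:higher}. Section \ref{sec:appl} contains the applications. The two appendices treat the adjoint module of $G_2$ and five dimension identities.

\subsection*{Conventions}
Vector spaces are complex and finite-dimensional. We fix $0<q<1$. For module categories and module C$^*$-categories we use the terminology of \cite{DNTY1}.

\section{Quantum affine algebras and buildings}\label{sec:prelim}

\subsection{Modules}
Let $(a_{ij})_{i,j\in I}$ be an affine Cartan matrix, twisted or not. Let $d_i$ be the coprime positive integers for which $(d_ia_{ij})$ is symmetric, and put
\[
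q_i=q^{d_i},\qquad Q_i=q_i^{-2}.
\]
Let $P=\Z^I$, with basis $(\varpi_i)$, and write $\eta=\sum_i\eta_i\varpi_i$. The simple roots are $\alpha_j=\sum_ia_{ij}\varpi_i$, and the Weyl group $W$ acts by $s_i\eta=\eta-\eta_i\alpha_i$. Let $P_k$ be the set of weights of level $k$. For $k>0$ it is a lattice in a Euclidean affine space, on which $W$ acts as a reflection group with fundamental alcove $\{\eta_i\ge0\text{ for all }i\}$.

For $J\subseteq I$, a \emph{$J$-module} is a space $V=\bigoplus_{\mu\in P}V[\mu]$ with operators $E_i,F_i$ $(i\in J)$ of degrees $\pm\alpha_i$ satisfying the Drinfeld--Jimbo relations, where $K_i$ acts on $V[\mu]$ by $q_i^{\mu_i}$. Tensor products are formed with
\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i .
\]
A module is \emph{unitary} if it is a Hilbert space with orthogonal weight spaces and $E_i^*=F_iK_i$. The $I$-modules form the rigid tensor category $\mcC$ of finite-dimensional type 1 modules over $U_q(\hat{\mathfrak g})$. Their weights have level zero.

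Let $J$ be a proper subset of $I$. Then $J$ is of finite type, so $J$-modules are semisimple and unitarizable. Dominance and height will refer to $J$. For antidominant $\eta$, let $V_\eta=V^J_\eta$ be the irreducible module of \emph{lowest} weight $\eta$, with unit lowest weight vector $v_\eta$. Put
\[
\Omega_\eta=\wt(V_\eta)\setminus\{\eta\},\qquad V_\eta^+=\bigoplus_{\mu\in\Omega_\eta}V_\eta[\mu].
\]
We write $S_i$ for the two-dimensional $\{i\}$-module of lowest weight $-\varpi_i$. Thus $S_i^+$ is its highest weight line.

\begin{Lem}\label{lem:cartan}
Let $\eta=\eta'+\eta''$ with $\eta',\eta''$ antidominant. The image $V^\sharp$ of $V_{\eta'}\otimes V_{\eta''}^+$ under the orthogonal projection $V_{\eta'}\otimes V_{\eta''}\to V_\eta$ is the sum of the weight spaces $V_\eta[\eta+\sum_im_i\alpha_i]$ such that $m_i\eta''_i\ne0$ for some $i\in J$.
\end{Lem}

\begin{proof}
Only such weights occur in $V_{\eta'}\otimes V^+_{\eta''}$. The orthogonal complement of $V^\sharp$ is $V_\eta\cap(V_{\eta'}\otimes v_{\eta''})$. The $R$-matrix $\mathcal R$ of type $J$ multiplies $v\otimes v_{\eta''}$ by $q^{-(\mu,\eta'')}$ if $v$ has weight $\mu$. Since $\mathcal R^*\mathcal R=\mathcal R_{21}\mathcal R$ is a module map, it is scalar on $V_\eta$. So $0\ne v\otimes v_{\eta''}\in V_\eta$ forces $(\mu-\eta',\eta'')=0$. This excludes the listed weights.
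\end{proof}

\subsection{Buildings}
We regard buildings as chamber systems \cite{Ro}. Throughout, $\mcB$ is a building of type $(W,I)$ in which \emph{every panel of type $i$ has $Q_i+1$ chambers}. Its residues of proper type are finite buildings.

If $Q=q^{-2}$ is a prime power, such a building exists in every type. Indeed, every affine Cartan datum is obtained by folding a symmetric one along an admissible diagram automorphism, with orbits of sizes $d_i$ \cite[14.1]{Lu}. Over any local field with residue field of order $Q$ there is a simply connected group, split by an unramified extension, for which Frobenius acts on the local Dynkin diagram by this automorphism \cite[\S4]{Ti}. Its Bruhat--Tits building has the required parameters. In the simply laced case the group is split.

\begin{Def}
For $k\ge1$, let $\Lambda_k$ be the set of pairs $x=(R_x,\lambda_x)$, where $\lambda_x\in P_k$ is dominant and $R_x$ is a residue of type $\{i\mid(\lambda_x)_i=0\}$.
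\end{Def}

These are the points of $\mcB$ obtained by marking the weights of level $k$ in every alcove. In the simply laced case, $\Lambda_1$ is the set of special vertices.

Let $T$ be a residue of proper type $J$. The $i$-adjacency operators $A_i$ on $\ell^2(T)$ satisfy the braid relations and $(A_i-Q_i)(A_i+1)=0$. So they define a representation of the Hecke algebra of $W_J$. We write $A_w$ and $Q_w$ for the products along a reduced word. Then $|T|=\sum_{w\in W_J}Q_w$, and the multiplicity of an irreducible Hecke module in $\ell^2(T)$ is its generic degree.

\section{Flat systems}\label{sec:systems}

A set $\Omega\subseteq P$ is \emph{$J$-closed} if it contains $\eta+\alpha_i,\eta+2\alpha_i,\dots,s_i\eta$ whenever $\eta\in\Omega$, $i\in J$ and $\eta_i<0$. The sets $\wt(V_\eta)$ and $\Omega_\eta$ are $J$-closed. Conversely, a $J$-closed set which contains an antidominant weight $\eta$ contains $\wt(V_\eta)$. This follows by induction on height, since any other weight lies above the bottom of some root string.

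\begin{Def}
Let $R$ be a residue of type $J\subseteq I$ and let $\Omega$ be $J$-closed. A \emph{system} $n$ on $(R,\Omega)$ consists of the following data.
\begin{itemize}
\item Vector spaces $n(c,\mu)$ for $c\in R$ and $\mu\in\Omega$. For a graded space $V$ with weights in $\Omega$ we put
\[
n_c(V)=\bigoplus_\mu V[\mu]\otimes n(c,\mu).
\]
\item For every panel $\pi\subseteq R$ of type $i$, a transitive family of isomorphisms $n_c(V)\to n_{c'}(V)$ $(c,c'\in\pi)$, natural in $\{i\}$-modules $V$ with weights in $\Omega$. We call them \emph{transports}, and use them to identify these spaces with one space $n_\pi(V)$.
\end{itemize}
We require the \emph{panel condition}
\begin{equation}\label{eq:panel}
n_\pi(V\otimes S_i)=\bigoplus_{c\in\pi}n_c(V\otimes S_i^+)
\end{equation}
for all $\{i\}$-modules $V$ such that $V\otimes S_i$ has weights in $\Omega$.

The system is \emph{flat} if transport along closed galleries of type $J'$ is the identity on $n_c(V)$, for all proper subsets $J'$ of $I$ contained in $J$ and all $J'$-modules $V$ with weights in $\Omega$. It is \emph{unitary} if the $n(c,\mu)$ are Hilbert spaces, the transports are unitary, and the sum in \eqref{eq:panel} is orthogonal, for unitary $V$. \emph{Morphisms} are families of linear maps $n(c,\mu)\to n'(c,\mu)$ commuting with the transports.
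\end{Def}

If $J$ is proper, $n$ is flat and $V$ is a $J$-module, we write $n(V)$ for the common value of the $n_c(V)$. A family of maps defined on the spaces $n_c(V)$ is \emph{parallel} along a panel if it is compatible with the transports there.

Let $V'$ be a $J$-module and let $\Omega'$ be $J$-closed, with $\wt(V')+\Omega'\subseteq\Omega$. Then
\begin{equation}\label{eq:action}
(n\odot V')_c(V)=n_c(V'\otimes V)
\end{equation}
defines a system on $(R,\Omega')$. It is flat if $n$ is flat, and unitary if $n$ and $V'$ are unitary. We have $(n\odot V')\odot V''=n\odot(V'\otimes V'')$.

A \emph{point} of $(R,\Omega)$ is a pair $z=(T,\mu)$, where $\mu\in\Omega$ is dominant for $J$ and $T\subseteq R$ is a residue of type $J_\mu=\{i\in J\mid\mu_i=0\}$. If $J_\mu$ is proper and $n$ is flat, the transports for the one-dimensional module $\C_\mu$ identify the spaces $n(c,\mu)$, $c\in T$. We denote the result by $n(z)$.

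Flat systems can be built one weight at a time.

\begin{Lem}\label{lem:step}
Suppose that $\eta\notin\Omega$, that $\Omega$ and $\Omega\cup\{\eta\}$ are $J$-closed, and that $J(\eta)=\{i\in J\mid\eta_i\le0\}$ is proper. To extend a flat system, or a morphism, from $\Omega$ to $\Omega\cup\{\eta\}$ is the same as to extend it on each $J(\eta)$-residue from $\wt(V_\eta^{J(\eta)})\setminus\{\eta\}$ to $\wt(V^{J(\eta)}_\eta)$. If $\eta$ is dominant, an extension is a choice of a vector space, or of a linear map, at each point of weight $\eta$.
\end{Lem}

\begin{proof}
Let $V$ be an irreducible $J'$-module whose weights lie in $\Omega\cup\{\eta\}$ and include $\eta$. Its lowest weight cannot lie in the closed set $\Omega$, so it equals $\eta$. Thus $J'\subseteq J(\eta)$ and $V\subseteq V_\eta^{J(\eta)}$. For the same reason, in a new instance of \eqref{eq:panel} with $V$ irreducible, the lowest weight of $V\otimes S_i$ is $\eta$. So the new data and conditions are the stated ones. For dominant $\eta$ the only new irreducible module is $\C_\eta$.
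\end{proof}

\section{Statement of the main theorem}\label{sec:main}

Fix $k\ge1$. The points of $(\mcB,P_k)$ form the set $\Lambda_k$. Let $\mcD_k(\mcB)$ be the category of flat systems on $(\mcB,P_k)$ which vanish at all but finitely many points and admit a unitary structure on each residue of proper type.

Let $\mcH(\Lambda_k)$ be the category of families of vector spaces $(Y(x,y))_{x,y\in\Lambda_k}$ which have finitely many nonzero entries in each row and column and are equivariant for the type preserving automorphisms of $\mcB$. It is a tensor category under convolution,
\[
(Y*Y')(x,z)=\bigoplus_yY(x,y)\otimes Y'(y,z).
\]
Unitary categories of this kind were studied in \cite{AV}.

\begin{Theorem}\label{thm:main}
Let $\mcB$ be a building of affine type with parameters $Q_i=q_i^{-2}$, and let $k\ge1$.
\begin{enumerate}
\item The functor $n\mapsto(n(x))_x$ is an equivalence of $\mcD_k(\mcB)$ with the category of finite-dimensional $\Lambda_k$-graded vector spaces. In particular, $\mcD_k(\mcB)$ is semisimple, with simple objects $n_x$, $x\in\Lambda_k$.
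\item Formula \eqref{eq:action} makes $\mcD_k(\mcB)$ a module category over $\mcC$. Every object admits a unitary structure, and the unitary systems form a module C$^*$-category over the unitary modules in $\mcC$.
\item The spaces $X_V(x,y)=(n_x\odot V)(y)$ define an exact faithful tensor functor $X\colon\mcC\to\mcH(\Lambda_k)$.
\end{enumerate}
\end{Theorem}

We deduce this from the following statement about finite buildings.

\begin{Theorem}\label{thm:ext}
Let $R$ be a residue of proper type $J$, and let $\eta$ be antidominant with $\eta_i<0$ for some $i\in J$. Every flat unitary system on $(R,\Omega_\eta)$ extends to a flat unitary system on $(R,\wt(V_\eta))$. The extension is unique up to a unitary isomorphism which is the identity on $\Omega_\eta$.
\end{Theorem}

\begin{Cor}\label{cor:class}
Let $R$ be a residue of type $J\subseteq I$. Suppose that $\Omega$ has an enumeration with $J$-closed initial segments, and that $J(\eta)$ is proper for all $\eta\in\Omega$. Then for each point $z$ there is a flat unitary system $n_z$ on $(R,\Omega)$ with $n_z(z)=\C$ which vanishes at all other points. If $n,n'$ are flat and unitarizable on residues of proper type, every family of linear maps $n(z)\to n'(z)$ comes from a unique morphism.
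\end{Cor}

\begin{proof}
Existence follows from Lemma \ref{lem:step} and Theorem \ref{thm:ext}. For morphisms it suffices, by the same lemma, to treat two unitary systems in the situation of Theorem \ref{thm:ext}. By uniqueness, the unitary automorphisms of $n\oplus n'$ on $\Omega_\eta$ extend. They span its endomorphism C$^*$-algebra, so all morphisms extend. The extension is unique, because by \eqref{eq:panel} the spaces $n_c(V_\eta^+)$, $c\in\pi$, span $n_\pi(V_\eta)$ if $\pi$ has type $i$ and $\eta_i<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Enumerate $P_k$ by increasing distance from an interior point of the fundamental alcove. If $\eta_i<0$, the weights $\eta+\alpha_i,\dots,s_i\eta$ are strictly closer to this point than $\eta$. So the initial segments are closed. Each $J(\eta)$ is proper since $k>0$. Corollary \ref{cor:class} now gives (1), and shows that the $n_x$ are unitary.

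Let $V\in\mcC$. The system $n_x\odot V$ is flat. It is unitarizable on each residue of proper type $J$, because $V$ is unitarizable as a $J$-module. For $c\in R_y$ we have
\begin{equation}\label{eq:X}
X_V(x,y)=\bigoplus_\mu V[\mu]\otimes n_x(c,\lambda_y+\mu).
\end{equation}
Suppose $n_x(c,\eta)\ne0$ with $\eta_i<0$. By \eqref{eq:panel}, $n_x(c',\eta')\neq0$ for some $c'$ in the $i$-panel of $c$ and some earlier weight $\eta'\in\eta+\Z\alpha_i$. So the gallery distance from $c$ to $R_x$ is bounded in terms of $\eta$. Only finitely many weights occur in \eqref{eq:X} as $y$ varies. Hence $X_V$ has finite rows and columns, and (2) follows.

By (1), $n_x\odot V=\bigoplus_yX_V(x,y)\otimes n_y$ canonically. This gives associative isomorphisms $X_V*X_{V'}\cong X_{V\otimes V'}$. The system $n_x$, with the identification $n_x(x)=\C$, is unique up to a unique isomorphism, so everything is equivariant. Exactness is clear from \eqref{eq:X}. If $V\ne0$, then $X_{V^*}*X_V$ surjects onto the unit, so $X_V\ne0$. Thus $X$ is faithful.
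\end{proof}

In Sections \ref{sec:one}--\ref{sec:higher} we prove Theorem \ref{thm:ext}, and all modules and systems there are unitary. We use induction on $|J|$, and for fixed $J$ on the number of weights of $V_\eta$. Ordering $\Omega_\eta$ by decreasing height, we may therefore apply Corollary \ref{cor:class} to $(R,\Omega_\eta)$. So the given system is a direct sum of systems $n_z$.

\section{The rank one case}\label{sec:one}

Let $J=\{i\}$ and $R=\pi$. In this section we write $q,Q,S$ for $q_i,Q_i,S_i$, and put $[m]=(q^{-m}-q^m)/(q^{-1}-q)$. The size of the panel enters through the identity
\[
q\,|\pi|=q(Q+1)=[2].
\]
We suppress one-dimensional tensor factors. Choose an orthonormal weight basis $e_\pm$ of $S$, with $e_+\in S^+$, such that
\[
r=q^{-1/2}e_+\otimes e_--q^{1/2}e_-\otimes e_+
\]
spans the one-dimensional submodule of $S\otimes S$. Let $p$ be the projection onto $S^+$.

\begin{Prop}\label{prop:one}
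Theorem \ref{thm:ext} holds if $|J|=1$.
\end{Prop}

\begin{proof}
Let $\eta_i=-m$ and $V'=V_{\eta+\varpi_i}$. Then $V'\otimes S=V_\eta\oplus Y$, where $Y$ is irreducible of dimension $m-1$, or zero if $m=1$. Form the Hilbert space
\[
N=\bigoplus_{c\in\pi}n_c(V'\otimes S^+),
\]
and let $\psi\colon N\to n_\pi(Y)$ be induced by the projection onto $Y$. We claim that $\psi\psi^*=1$.

We may assume $m\ge2$. Let $f_l$ be the projection onto the top component of $S^{\otimes l}$, so that $V'$ and $Y$ are the images of $f_{m-1}$ and $f_{m-2}$. The isometric inclusion $Y\to V'\otimes S$ is $j=([m-1]/[m])^{1/2}(f_{m-1}\otimes1)(1\otimes r)$. Wenzl's recursion \cite{We} reads
\[
f_{m-1}=f_{m-2}\otimes1-\frac{[m-2]}{[m-1]}(f_{m-2}\otimes1)(1\otimes rr^*)(f_{m-2}\otimes1).
\]
Since $(1\otimes p)r=-q^{1/2}e_-\otimes e_+$ and $(1\otimes e_-^*)rr^*(1\otimes e_-)=q^{-1}p$, it gives
\[
[m]\,j^*(1\otimes p)j=q[m-1]-[m-2]\,f_{m-2}(1\otimes p)f_{m-2},
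\]
where the last term is absent for $m=2$. The operator $\psi\psi^*$ is the sum over $c$ of the operators which $j^*(1\otimes p)j$ induces on $n_c(Y)=n_\pi(Y)$. By \eqref{eq:panel}, the operators induced by $1\otimes p$ on $n_\pi(S^{\otimes(m-2)})$ sum to $1$. Hence $[m]\psi\psi^*=[2][m-1]-[m-2]=[m]$, as claimed.

Thus $N=\ker\psi\oplus n_\pi(Y)$ as a Hilbert space. The projection $V'\otimes S^+\to V_\eta^+$ is bijective by Lemma \ref{lem:cartan} and a dimension count. The first component of the isometry $n_c(V'\otimes S^+)\to N$ therefore defines an isometry $n_c(V_\eta^+)\to\ker\psi$. Let $n(c,\eta)$ be the orthogonal complement of its image. Then $n_c(V_\eta)=\ker\psi$ for all $c$. This defines the transports, and \eqref{eq:panel} holds by construction. Conversely, in any extension \eqref{eq:panel} identifies $n_\pi(V'\otimes S)$ with $N$, so the extension has this form.
\end{proof}

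We record the two smallest cases. If $V$ is irreducible of dimension two, then
\begin{equation}\label{eq:two}
n_\pi(V)=\bigoplus_{c\in\pi}n_c(V^+).
\end{equation}
Next let $\nu$ be the middle weight of $S\otimes S$. By \eqref{eq:panel},
\begin{equation}\label{eq:four}
n_\pi(S\otimes S)=\bigoplus_{c\in\pi}n_c(S^+\otimes S^+)\ \oplus\ \bigl(\ell^2(\pi)\otimes n(\pi,\nu)\bigr),
\end{equation}
where $\delta_c\in\ell^2(\pi)$ corresponds to $e_-\otimes e_+$ at the chamber $c$. The inner product of $r$ with $\delta_c$ does not depend on $c$. So the one-dimensional submodule corresponds to the constant functions on $\pi$.

Let $V$ be the three-dimensional submodule and $v\in V[\nu]$ a unit vector. At $c$, the vector $v$ corresponds to the normalized projection of $\delta_c$ to the functions of sum zero. Hence, for $c\ne c'$,
\begin{equation}\label{eq:three}
\langle(v\otimes\xi)_c,(v\otimes\xi')_{c'}\rangle=-Q^{-1}\langle\xi,\xi'\rangle .
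\end{equation}
The only relations among these vectors are $\sum_c(v\otimes\xi)_c=0$. The orthogonal complement of their span in $n_\pi(V)$ is the orthogonal sum of the highest weight parts at the various chambers.

\section{The rank two case}\label{sec:two}

\subsection{Extremal weights and small modules}
In this subsection $J$ is any proper subset of $I$.

\begin{Lem}\label{lem:extremal}
Let $V$ be an irreducible $J$-module of highest weight $\lambda$, and let $z=(T,\lambda)$ be a point. There is a flat system on $(R,\wt(V))$ with $n(z)=\C$ which vanishes at all other points and has $\dim n_c(V)=1$ for all $c$.
\end{Lem}

\begin{proof}
For $c\in R$ put $\mu(c)=w\lambda$, where $w$ is the Weyl distance from $c$ to a chamber of $T$. Let $n(c,\mu)$ be $\C$ for $\mu=\mu(c)$, and zero otherwise. Choose a unit vector in each extremal weight space of $V$. This identifies every $n_c(V)$ with $\C$.

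Consider a panel of type $i$. Either $\mu(c)$ is constant with $\mu(c)_i=0$, or one chamber has a weight $\mu$ with $\mu_i>0$ and all others have the weight $s_i\mu$. As these weights are extremal, only one irreducible $\{i\}$-module with weights in $\wt(V)$ contains them, and it occurs once in $V$. So our identifications define natural transports. Condition \eqref{eq:panel} is nontrivial only in the second case, where both sides are the highest weight line at the distinguished chamber. Finally, an irreducible $J'$-module with weights in $\wt(V)$ on which $n_c$ is nonzero occurs in $V$. So the system is flat.
\end{proof}

Call a $J$-module \emph{small} if its irreducible $\{i\}$-submodules have dimension at most three, for all $i\in J$. Let $V$ be small and let $\mu$ be a dominant weight. For $i\in J_\mu$, let $\tau_i$ be the operator on $V[\mu]$ which is $1$ on $\ker E_i$ and $-Q_i^{-1}$ on its orthogonal complement. These are restrictions of Lusztig's symmetries, so they satisfy the braid relations \cite[5.2, 39.4]{Lu}. The operators $Q_i\tau_i$ thus make $V[\mu]$ a Hecke module. It deforms the classical weight space.

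For a point $z=(T,\mu)$ put
\[
D_z=\bigl(V[\mu]\otimes\ell^2(T)\bigr)\Big/\sum_{i\in J_\mu}\operatorname{im}(Q_i\tau_i\otimes1-1\otimes A_i).
\]
The dimension of $D_z$ is the sum of the generic degrees of the constituents of $V[\mu]$. We denote it by $\deg V[\mu]$. For a system $n$ whose values at the points are defined, put
\[
D(V)=\bigoplus_zD_z\otimes n(z).
\]
By Section \ref{sec:one}, $D(V)$ is generated by the spaces $n_c(V[\mu])$ with $\mu$ dominant, subject to the relations which hold among them inside single panels.

\begin{Lem}\label{lem:small}
If $V$ is small and $n$ is flat on $(R,\wt(V))$, then the canonical map $D(V)\to n(V)$ is bijective.
\end{Lem}

\begin{proof}
By \eqref{eq:two} and \eqref{eq:four}, a vector of weight $\mu$ with $\mu_i<0$ is a combination of vectors of higher weight in the same $i$-panel. So the map is surjective.

The same formulas show that, for distinct $i$-adjacent chambers $c,c'$, the spaces $n_c(V[\mu])$ and $n_{c'}(V[\mu'])$ are orthogonal unless $s_i\mu'\in\mu+\Z_{\ge0}\alpha_i$. Now let $c,c'$ have Weyl distance $w$, and apply this along a minimal gallery. We find that the two spaces are orthogonal unless $w\mu'\ge\mu$, and that in case of equality only the sequence of reflected weights contributes.

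Let $\mu,\mu'$ be dominant. A nonzero inner product gives $\mu'\ge w\mu'\ge\mu$. By symmetry $\mu=\mu'$, and $w\in W_{J_\mu}$. So different points give orthogonal subspaces. By \eqref{eq:three}, the Gram operator on $V[\mu]\otimes\ell^2(T)$ is
\begin{equation}\label{eq:gram}
G=\sum_{w\in W_{J_\mu}}\tau_w\otimes A_w .
\end{equation}
On the orthogonal complement of the defining relations of $D_z$ we have $(1\otimes A_w)f=(Q_w\tau_w^*\otimes1)f$. Hence $Gf=\sum_w(Q_w\tau_w\tau_w^*\otimes1)f$ there, and $\langle Gf,f\rangle\ge\|f\|^2$. This proves injectivity.
\end{proof}

\subsection{Good weights}
From now on $|J|=2$. Let $n$ be a flat system on $(R,\Omega_\eta)$ and write $V=V_\eta$. Call a panel of type $i$ \emph{negative} if $\eta_i<0$. For a negative panel, Proposition \ref{prop:one} defines the space $n_\pi(V)$, and the $n_c(V^+)$, $c\in\pi$, span it. For any other panel $V^+$ is an $\{i\}$-module, so $n_\pi(V^+)$ is defined.

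Let $H(V)$ be the quotient of $\bigoplus_{c\in R}n_c(V^+)$ by all linear relations which hold in these spaces. Every negative panel has a canonical map $n_\pi(V)\to H(V)$.

\begin{Def}
The weight $\eta$ is \emph{good} if, for every $n$, there is an inner product on $H(V)$ for which all these canonical maps are unitary.
\end{Def}

Theorem \ref{thm:ext} holds for a good weight. Indeed, let $n(c,\eta)$ be the orthogonal complement of $n_c(V^+)$ in $H(V)$. On negative panels this is the rank one extension, and along the other panels the complement is constant. The extension is flat, since $n_c(V)=H(V)$ for all $c$. For any flat extension $\tilde n$, the canonical map $H(V)\to\tilde n(V)$ is unitary, as one sees on a negative panel. This gives uniqueness.

Goodness depends only on the coordinates $\eta_i$, $i\in J$, since we can tensor with one-dimensional $J$-modules. We first reduce to fundamental weights.

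\begin{Lem}\label{lem:sum}
Let $\eta=\eta'+\eta''$ with $\eta'$ antidominant and $\eta''$ good. Let $V^\sharp$ be as in Lemma \ref{lem:cartan}. Call a panel of type $i$ \emph{marked} if $\eta_i''<0$. There exist a Hilbert space $N$, a linear map $\varphi\colon N\to H(V)$, and unitaries $u_\pi\colon n_\pi(V)\to N$ for the marked panels, with the following properties.
\begin{enumerate}
\item The composition $\varphi u_\pi$ is the canonical map.
\item The restriction $u_c$ of $u_\pi$ to $n_c(V^\sharp)$ is the same for all marked $\pi\ni c$. The maps $u_c$ are parallel along unmarked panels.
\end{enumerate}
\end{Lem}

\begin{proof}
Write $V'=V_{\eta'}$, $V''=V_{\eta''}$ and $V'\otimes V''=V\oplus Y$. The weights of $Y$ lie in $\Omega_\eta$. Let $H'$ be the Hilbert space $H(V'')$ formed for the flat system $n\odot V'$ on $\Omega_{\eta''}$. It is generated by the spaces $n_c(V'\otimes V''^+)$. For a marked panel, uniqueness in rank one gives
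\[
H'=n_\pi(V'\otimes V'')=n_\pi(V)\oplus n_\pi(Y).
\]

The projections of $V'\otimes V''^+$ to $V^\sharp$ and $Y$ induce maps $\varphi\colon H'\to H(V)$ and $\psi\colon H'\to n(Y)$. They respect the relations from marked panels by the decomposition above. They respect those from unmarked panels of type $i$, because the projections are maps of $\{i\}$-modules.

Put $N=\ker\psi$. For every marked panel this is the summand $n_\pi(V)$, which defines $u_\pi$ and proves (1). Any $\xi\in n_c(V^\sharp)$ is the projection of some $y\in n_c(V'\otimes V''^+)$. Then $u_\pi\xi$ is the orthogonal projection to $N$ of the class of $y$ in $H'$. This proves (2).
\end{proof}

\begin{Prop}\label{prop:reduce}
Write $J=\{1,2\}$. If the weights with coordinates $(-1,0)$ and $(0,-1)$ are good, then every weight $\eta$ in Theorem \ref{thm:ext} is good.
\end{Prop}

\begin{proof}
Suppose first that, in Lemma \ref{lem:sum}, $\eta$ and $\eta''$ are negative at the same indices. Then $V^\sharp=V^+$, and the maps $u_c$ define a linear map $\iota\colon H(V)\to N$. It satisfies $\varphi\iota=1$, and its composition with each canonical map is $u_\pi$. So $\iota$ is bijective and $\eta$ is good. It therefore suffices to treat the coordinates $(-1,-1)$.

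Take $\eta''$ with coordinates $(-1,0)$. As a $\{2\}$-module, $V$ is the sum of $V^\sharp$ and a two-dimensional module containing $v_\eta$. By \eqref{eq:two}, the relations from panels of type $2$ involve only $V^\sharp$. So we may define $\iota\colon H(V)\to N$ on $n_c(V^+)$ by using $u_\pi$ for the panel $\pi\ni c$ of type $1$. As before, $\iota$ is bijective. We obtain an inner product $g_1$ on $H(V)$ for which the canonical maps of type $1$ are unitary. By symmetry there is such an inner product $g_2$ for type $2$.

Both restrict to the given inner product on every $n_c(V^+)$. Write $g_1=g_2(B\,\cdot,\cdot)$ with $B$ positive. For a panel $\pi$ of type $2$, formula \eqref{eq:two} gives an orthonormal basis of $n_\pi(V)$ each of whose vectors lies in some $n_c(V^+)$. Hence $\Tr B=\dim H(V)$. By symmetry, $\Tr B^{-1}=\dim H(V)$. Since $B+B^{-1}\ge2$, we conclude that $B=1$.
\end{proof}

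\begin{Prop}\label{prop:fund}
If $V_\eta$ is a fundamental module, then $\eta$ is good.
\end{Prop}

\begin{proof}
The adjoint module of $G_2$ is treated in Appendix \ref{app:G2}. The other fundamental modules are small. We may assume $n=n_z$.

Suppose that $z$ has the highest weight. Lemma \ref{lem:extremal} gives a flat extension. The map $D(V)\to H(V)$ is surjective, and its composition with $H(V)\to n(V)$ is bijective by Lemma \ref{lem:small}. So $H(V)=n(V)$, as required. This settles the minuscule modules.

It remains to consider the five-dimensional module of $B_2$ and the seven-dimensional module of $G_2$, with $z=(R,0)$. Let $\alpha$ and $\beta$ be the short and long simple roots, and let $Q$ be the short parameter. The weights in $\Omega_\eta$ at which $n$ is nonzero are $0,-\alpha$ for $B_2$, and $0,-\alpha,-\alpha-\beta$ for $G_2$. Each nonzero weight in these lists has one negative and one positive coordinate. The generators of these weights can therefore be eliminated in a unique way, and $H(V)=D_z$.

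The space $D_z$ is generated by vectors $[c]$, $c\in R$. Here $\tau_\alpha=-Q^{-1}$ and $\tau_\beta=1$. The operator \eqref{eq:gram} is a positive multiple of the Hecke idempotent of this character, so it defines an inner product on $D_z$. The number $\langle[c],[c']\rangle$ is the product of the $\tau_i$ along a minimal gallery from $c$ to $c'$.

Let $\pi$ be a negative panel. By \eqref{eq:two} and \eqref{eq:three}, $n_\pi(V)$ is the orthogonal sum of the span of the $[c]$, $c\in\pi$, and of the spaces $n_b(V[-\alpha])$. Here $b$ runs over $\pi$ for $B_2$, and over the chambers $\beta$-adjacent to a chamber of $\pi$ for $G_2$. The space $n_b(V[-\alpha])$ is spanned by the vectors
\[
y_{b,d}=[d]+Q^{-1}[b],\qquad d\text{ $\alpha$-adjacent to }b .
\]
In $D_z$, the vector $y_{b,d}$ is orthogonal to $[c]$ whenever a minimal gallery from $c$ to $d$ passes through $b$. All the chambers involved are joined by alternating galleries of length at most $3$ for $B_2$, and at most $5$ for $G_2$. Such galleries are minimal. So the summands above remain orthogonal in $D_z$. Each summand is spanned by vectors from one panel, so it embeds isometrically. Thus $n_\pi(V)\to D_z$ is an isometry.

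Since $\dim n(b,-\alpha)=Q-1$, the dimension of $n_\pi(V)$ is
\[
1+(Q-1)(1+Q^2)=Q(Q^2-Q+1),\qquad\text{respectively}\qquad Q+(Q+1)Q^3(Q-1)=Q(Q^4-Q^2+1).
\]
In both cases this equals the generic degree $|R|/\sum_wQ_w\tau_w^2=\dim D_z$. So the isometry is unitary.
\end{proof}

This proves Theorem \ref{thm:ext} for $|J|=2$.

\section{The higher rank case}\label{sec:higher}

Let $|J|\ge3$, and choose $l\in J$ with $\eta_l<0$. Proposition \ref{prop:one} defines the spaces $n(c,\eta)$ and the transports of type $l$. For $j\ne l$, the rank two case gives unique transports of type $j$ such that the system is flat on the residues of type $\{l,j\}$. We call the result the \emph{$l$-flat extension}. Any flat extension is of this form, so it only remains to prove flatness.

\begin{Lem}\label{lem:three}
If $|J|=3$ and $\eta=-\varpi_l$, then the $l$-flat extension is flat.
\end{Lem}

\begin{proof}
Since $I$ is affine and $J$ is proper, $J$ has no component of type $G_2$. So $V=V_\eta$ is small. We construct parallel linear maps $\varphi_c\colon n_c(V)\to D(V)$ which are the canonical maps in dominant weights. This is an argument of diamond lemma type \cite{Be}.

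We use descending induction on the height of a weight $\mu$. Assume that $\varphi$ is defined in greater heights and respects all relations in panels among vectors of those heights. If $\mu$ is dominant, we use the canonical map. The new relations are among those defining $D(V)$.

Otherwise choose $i$ with $\mu_i<0$. A vector of weight $\mu$ is a combination of higher vectors in its $i$-panel, and we define $\varphi$ accordingly. It then respects the relations of type $i$. A type $j$ with $\mu_j>0$ gives no new relations. So let $j\ne i$ and $\mu_j\le0$.

Let $V'$ be the $\{i,j\}$-submodule of $V$ with weights in $\mu+\Z\alpha_i+\Z\alpha_j$. The transports for $V'$ are flat on each residue $R'$ of type $\{i,j\}$. This is clear if $l\in\{i,j\}$, and otherwise $\wt(V')\subseteq\Omega_\eta$. Consider the vectors in $n|_{R'}(V')$ whose weights are $\{i,j\}$-dominant and higher than $\mu$. By Lemma \ref{lem:small} and the inductive hypothesis, $\varphi$ defines a linear map $\psi$ on their span. Expressing vectors repeatedly through higher ones, we see that $\varphi$ agrees with $\psi$ in all weights of $V'$ higher than $\mu$, and also in weight $\mu$. Hence $\varphi$ respects the relations of type $j$, since these hold in $n|_{R'}(V')$. This completes the construction.

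The maps $\varphi_c$ are parallel, so they have the same image. They are therefore surjective, and
\begin{equation}\label{eq:ineq}
\dim D(V)\le\dim n_c(V).
\end{equation}
If equality holds, they trivialize the transports, and the extension is flat. It suffices to prove equality for the systems $n_z$.

Choose a positive character $d$ of $P$ with $d(\alpha_i)=Q_i^{-1}$ for $i\in J$. Put $d(z)=d(\mu)$ for $z=(T,\mu)$. We claim that
\begin{equation}\label{eq:mass}
\sum_zd(z)\dim n_z(c,\mu)=d(\mu).
\end{equation}
This is clear for dominant $\mu$. If $\mu_i<0$, apply \eqref{eq:panel} to the irreducible $\{i\}$-module of lowest weight $\mu+\varpi_i$. This expresses $\dim n(c,\mu)$ linearly through the dimensions in higher weights. The function $d$ satisfies the same recursion, because
\[
d(-\varpi_i)+d(\alpha_i-\varpi_i)=(Q_i+1)\,d(\alpha_i-\varpi_i).
\]
The claim follows by induction.

Let $N_\mu$ be the number of points of weight $\mu$. Sum the inequalities \eqref{eq:ineq} for the systems $n_z$ with the weights $d(z)$. By \eqref{eq:mass}, they are all equalities provided that
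\begin{equation}\label{eq:count}
\sum_{\mu\text{ dominant}}d(\mu)\,N_\mu\deg V[\mu]=\sum_\mu d(\mu)\dim V[\mu].
\end{equation}
This identity is verified in Appendix \ref{app:dim}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:ext}]
Let $n$ be the $l$-flat extension. Suppose first that $|J|=3$, and put $V'=V_{\eta+\varpi_l}$. Then $n\odot V'$ is a system on $\wt(V_{-\varpi_l})$. It is flat on $\Omega_{-\varpi_l}$, and it is the $l$-flat extension of its restriction to that set. By Lemma \ref{lem:three}, the transports on $n_c(V'\otimes V_{-\varpi_l})$ are flat. Hence so are those for the summand $V_\eta$, and $n$ is flat.

If $|J|>3$, every pair of indices lies in a three-element subset of $J$ containing $l$. So $n$ is flat on all residues of rank two. Buildings are simply $2$-connected \cite[Theorem 4.3]{Ro}: every closed gallery can be contracted by modifications inside such residues. Hence $n$ is flat.
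\end{proof}

\section{Hecke correspondences and the Yang--Baxter equation}\label{sec:appl}

\subsection{Finite quotients}
Let a group $\Gamma$ of type preserving automorphisms act freely on $\Lambda_k$. Then $Y\mapsto\bigl(\bigoplus_{\gamma\in\Gamma}Y(x,\gamma y)\bigr)$ is a tensor functor from $\mcH(\Lambda_k)$ to matrices of vector spaces indexed by $\Gamma\backslash\Lambda_k$.

\begin{Cor}
Let $G$ be a simply connected simple group over a $p$-adic field whose building has parameters $q_i^{-2}$. For every torsion-free cocompact lattice $\Gamma$ in $G$, the finite set $\Gamma\backslash\Lambda_k$ labels the simple objects of a semisimple module category over $\mcC$. It is unitary on unitary modules.
\end{Cor}

Such lattices exist by \cite{BH} and Selberg's lemma. So the corollary applies in every affine type, whenever $q^{-2}$ is a prime power.

\subsection{Minuscule modules}
Assume that the Cartan matrix is symmetric and $k=1$. Let $V\in\mcC$ be \emph{minuscule}: its weights are nonzero, form one $W$-orbit, have multiplicity one, and have coordinates in $\{0,\pm1\}$. For a special node $i$, the module $V$ is irreducible over $I\setminus\{i\}$. Its highest weight is $\varpi_{i'}-\varpi_i$ for some special node $i'$.

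\begin{Prop}\label{prop:hecke}
Let $y$ be a vertex of special type $i$. The space $X_V(x,y)$ is one-dimensional if $x$ is a neighbour of $y$ of type $i'$, and zero otherwise. In the first case it is $V[\varpi_{i'}-\varpi_i]\otimes n_x(x)$, taken at any chamber containing $x$ and $y$.
\end{Prop}

\begin{proof}
Restrict $n_x$ to $R_y$ and to the weights of $V\otimes\C_{\varpi_i}$. The points there correspond to the neighbours of $y$ of type $i'$. By Corollary \ref{cor:class}, the restriction is either zero or the system of Lemma \ref{lem:extremal}.
\end{proof}

Thus $X_V$ is the trivial line bundle on a minuscule Hecke correspondence. Applying $X$ to the trigonometric $R$-matrices of minuscule modules gives solutions of the Yang--Baxter equation on paths in $\mcB$. We now compute the basic one.

Let $\mcB$ have type $\tilde A_{N-1}$, $N\ge2$, and order $Q=q^{-2}$. A \emph{path} is a sequence of adjacent vertices whose types in $\Z/N$ decrease by one at each step. A path $(x,y,z)$ is \emph{folded} if it lies in a chamber. In that case there are $Q+1$ paths $(x,y',z)$, and they are all folded. On the span of the paths of length two, define $\Pi$ and $M$ to be zero on unfolded paths, and put
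\[
\Pi(x,y,z)=(x,y,z),\qquad M(x,y,z)=\sum_{y'}(x,y',z)
\]
on folded ones.

\begin{Theorem}\label{thm:R}
Up to a scalar function, the image under $X$ of the $R$-matrix of the vector representation is
\[
\check R(u)=1+(u-1)\Pi+\frac{u(u-1)}{Q-u}M .
\]
It is unitary for $|u|=1$, and on paths of length three it satisfies
\[
\check R_1(u)\check R_2(uv)\check R_1(v)=\check R_2(v)\check R_1(uv)\check R_2(u).
\]
\end{Theorem}

\begin{proof}
Let $V(\zeta)$ have the basis $v_j$, $j\in\Z/N$, of weights $\varpi_j-\varpi_{j-1}$, with $E_jv_{j+1}=\zeta v_j$ and $F_jv_j=\zeta^{-1}v_{j+1}$. Let $\sigma\colon V(\zeta)\otimes V(\zeta')\to V(\zeta')\otimes V(\zeta)$ be Jimbo's intertwiner \cite{Ji}, normalized to fix the vectors $v_j\otimes v_j$. It satisfies the Yang--Baxter equation. Put $u=(\zeta/\zeta')^N$.

The vectors $v_j,F_jv_j$ identify an $\{j\}$-submodule of each factor with $S_j$, up to a one-dimensional factor. On $S_j\otimes S_j$, the map $\sigma$ is $1$ on the three-dimensional component. It is a scalar $\kappa$ on $s=v_j\otimes F_jv_j-qF_jv_j\otimes v_j$. Since
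\[
F_{j+N-1}\cdots F_{j+1}\,s=(\zeta'^{-N}-q^2\zeta^{-N})\,v_j\otimes v_j ,
\]
we find $\kappa=(u-q^2)/(1-q^2u)=(Qu-1)/(Q-u)$.

Take a path $(x,y,z)$ of types $(j+1,j,j-1)$. By Proposition \ref{prop:hecke}, its vector in $X_{V(\zeta)\otimes V(\zeta')}(x,z)$ is obtained as follows. Start with $v_{j+1}$ at a chamber containing $x$ and $y$. Transport it within $R_y$ to a chamber containing $y$ and $z$, and append $v_j$.

If the path is folded, no transport is needed. The vector is $v_{j+1}\otimes v_j=\zeta\,F_jv_j\otimes v_j$, at a chamber of a panel of type $j$ which parametrizes the choices of $y$. By \eqref{eq:four}, $\sigma$ acts on these paths as
\[
\frac{\zeta}{\zeta'}\Bigl(1+\frac{\kappa-1}{Q+1}M\Bigr)=\frac\zeta{\zeta'}\Bigl(1+\frac{u-1}{Q-u}M\Bigr).
\]

If the path is not folded, we can transport along a gallery of type $(j+1,\dots,j+N-1)$. At a step of type $i$, the vector lies at the top of a two-dimensional $\{i\}$-module. By \eqref{eq:two} and naturality, the transport has the form $v\otimes\xi\mapsto F_iv\otimes\xi'$, where $\xi'$ does not depend on $\zeta$. So the vector of the path is $\zeta^{1-N}v_j\otimes v_j\otimes\xi''$, with $\xi''$ independent of $\zeta$ and $\zeta'$. Hence $\sigma$ acts on this path as $(\zeta'/\zeta)^{N-1}$.

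Multiplying $\sigma$ by $(\zeta/\zeta')^{N-1}$ gives $\check R(u)$. It is normal with eigenvalues $1$, $u$ and $u\kappa$, so it is unitary for $|u|=1$.
\end{proof}

Triangle presentations describe the type rotating groups which act simply transitively on the vertices of a building of type $\tilde A_{N-1}$; see \cite{Jo}. They exist for all $N\ge3$ and all prime powers $Q$ \cite{CS}.

\begin{Cor}
Let $\Gamma$ be such a group, and put $m=(Q^N-1)/(Q-1)$. Then $\check R(u)$ descends to a solution of the Yang--Baxter equation on $\C^m\otimes\C^m$. Moreover, the category of $U_q(\widehat{\mathfrak{sl}}_N)$-modules with weights in the root lattice has an exact faithful fiber functor which sends $V(\zeta_1)\otimes\dots\otimes V(\zeta_N)$ to $(\C^m)^{\otimes N}$.
\end{Cor}

\begin{proof}
The operators $\Pi$ and $M$ commute with $\Gamma$, and the $\Gamma$-orbits of paths are the words in $m$ letters. This gives the first claim. If $n_x(c,\eta)\ne0$, then $\eta-\lambda_x$ lies in the root lattice. So by \eqref{eq:X}, the modules in question preserve the types of vertices. The type preserving subgroup of $\Gamma$ acts simply transitively on the vertices of type $0$. The corresponding quotient has one simple object, and Proposition \ref{prop:hecke} gives the dimension.
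\end{proof}

\begin{Rem}
Nothing in Sections \ref{sec:systems} and \ref{sec:one}--\ref{sec:higher} changes if $R$ is an arbitrary finite building with the type and parameters of a simple compact Lie algebra $\mathfrak u$. One gets a module C$^*$-category over the category $\Rep_q(\mathfrak u)$ of \cite{DNTY1}. Its simple objects are the points of $(R,P)$, where $P$ is now the weight lattice of $\mathfrak u$. The fusion rules are locally finite, because $n_x(c,\eta)\ne0$ implies $\eta\le\lambda_x$.
\end{Rem}

\appendix

\section{The adjoint module of $G_2$}\label{app:G2}

We finish the proof of Proposition \ref{prop:fund}. Let $\alpha$ and $\beta$ be the short and long simple roots, and let $Q$ be the short parameter. Let $V$ be the adjoint module, with lowest weight $\eta=-3\alpha-2\beta$. The negative panels are the long ones.

Let $L$ be the seven-dimensional module. Its lowest weight $\theta=-2\alpha-\beta$ is already known to be good. The module $L\otimes L$ contains $V$ and a copy $L^\flat$ of $L$. We write $\pr$ for the projection onto $V$. As an $\alpha$-module, $L=L^\sharp\oplus S$, where $S$ has the weights $\theta$ and $\theta+\alpha$. Let $Y$ be the orthogonal complement of $S\otimes S$. It is the sum of the weight spaces of $L\otimes L$ other than $2\theta$, $\eta$ and $\eta+\alpha$. In particular it contains $V^+$ and $L^\flat$.

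\subsection*{Step 1: an ambient Hilbert space}
Extend $n$ to the weights in $W_J(2\theta)\setminus\{2\theta\}$, taking zero at the dominant one. This needs only Proposition \ref{prop:one}. Extend it also to $\eta$ on the long panels. We have no short transport in weight $\eta$. It is not needed to define $n\odot L$ on $\Omega_\theta$, because $\eta$ is not a weight of $L\otimes L^\sharp$. The system $n\odot L$ is flat there, since the only irreducible $J$-module with weights in $\Omega_\theta$ is trivial.

Let $H'$ be the Hilbert space $H(L)$ for this system. It comes with isometries $b_c\colon n_c(L\otimes L^+)\to H'$, which are parallel along long panels. For a short panel $\pi$, two applications of \eqref{eq:panel} give
\begin{equation}\label{eq:G2}
H'=n_\pi(L\otimes L^\sharp)\oplus\bigoplus_{c\in\pi}n_c(L\otimes S^+)=n_\pi(Y)\oplus\bigoplus_{c\in\pi}n_c(S\otimes S^+).
\end{equation}
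We use this to extend $b_c$ to an isometry on $n_c(Y+L\otimes L^+)$.

\subsection*{Step 2: an embedding of $H(V)$}
The projection onto $L^\flat$ induces a map $H'\to n(L^\flat)$. In \eqref{eq:G2} it is the orthogonal projection onto $n_\pi(L^\flat)$. So its adjoint is the restriction of $b_c$, for every $c$. Hence the maps $b_c$ are parallel on $L^\flat$ along all panels.

Let $Z\subset L\otimes L$ be the sum of the weight spaces other than $2\theta$, $\eta$ and $\eta+\beta$. It is a $\beta$-module. We claim that
\[
Z=\bigl(Z\cap(L\otimes L^+)\bigr)+L^\flat .
\]
The quotient map $L\otimes L\to L\otimes(L/L^+)\cong L$ commutes with the $E_i$. It sends $Z$ to the sum of the weight spaces $0,\alpha,\alpha+\beta,2\alpha+\beta$. It is injective on lowest weight vectors, so the image of $L^\flat$ contains $L[0]$. Under the $E_i$, this line generates those four weight spaces. The claim follows. So the $b_c$ are parallel on $Z$ along long panels.

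By \eqref{eq:two}, the relations of $H(V)$ from long panels involve only $V\cap Z$. Those from short panels hold in $n_\pi(Y)$. Hence the $b_c$ define a map $\iota\colon H(V)\to H'$. In the other direction, $\pr$ induces a map $\varphi\colon H'\to H(V)$. Indeed, the relations of $H'$ from short panels involve only $L\otimes L^\sharp$, which $\pr$ maps into $V^+$. By \eqref{eq:G2} we have $\varphi\iota=1$. Thus $e=\iota\varphi$ is an idempotent on $H'$.

\subsection*{Step 3: unitarity}
Let $a_c\colon n_c(V)\to H'$ be the canonical map of the long panel through $c$, followed by $\iota$. On $n_c(L\otimes L^+)$ we have
\begin{equation}\label{eq:ab}
eb_c=a_c\pr,\qquad a_c^*b_c=\pr .
\end{equation}
The first identity is the definition of $\varphi$. The second can be tested against the spaces $n_{c'}(V^+)$ for $c'$ in the same long panel. There it holds because $b_{c'}$ is isometric.

We compute traces using \eqref{eq:G2}. On $n_\pi(Y)$, the operator $e$ is the orthogonal projection onto $n_\pi(V^+)$. It vanishes on $n_c(S^+\otimes S^+)$. The remaining vectors have the form $y=b_c(e_-\otimes e_+\otimes\xi)$ with $\xi\in n(c,\eta)$. Since $v_\eta$ spans the one-dimensional submodule of $S\otimes S$, we have $\pr(e_-\otimes e_+)=\gamma v_\eta$ with $|\gamma|^2=(Q+1)^{-1}$. By \eqref{eq:ab},
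\[
\langle ey,y\rangle=|\gamma|^2\|\xi\|^2,\qquad \|ey\|^2=|\gamma|^2\|a_c(v_\eta\otimes\xi)\|^2 .
\]
By \eqref{eq:two}, $n_c(V[\eta])$ is an orthogonal sum of spaces $n_{c'}(V[\eta+\beta])$, and $a_c$ is isometric on each of them. Choosing an orthonormal basis accordingly, we get
\[
\Tr(e^*e)=\Tr e=\dim n_\pi(V^+)+\frac1{Q+1}\sum_{c\in\pi}\dim n(c,\eta)=\frac1{|\pi|}\sum_{c\in\pi}\dim n_c(V).
\]

For an idempotent, $\|e-e^*\|_2^2=2\Tr(e^*e)-2\Tr e$. So $e=e^*$. Now \eqref{eq:ab} gives
\[
a_c^*a_c\pr=a_c^*eb_c=a_c^*b_c=\pr .
\]
The map $\pr\colon L\otimes L^+\to V$ is surjective, since $V\cap(L\otimes v_\theta)$ is stable under the $F_i$ and does not contain $v_\eta$. Hence $a_c$ is an isometry into $eH'\cong H(V)$. The dimension of $eH'$ is the average of the numbers $\dim n_c(V)$, $c\in\pi$, so every $a_c$ is surjective. Thus $\eta$ is good.

\section{Dimension identities}\label{app:dim}

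We verify \eqref{eq:count} for the fundamental modules in rank three. Components of $J$ which act trivially can be ignored. If $V$ is minuscule with highest weight $\lambda$, then $\deg V[\lambda]=1$ and $N_\lambda=\sum_wQ_w$, summed over the minimal representatives of $W_J/W_{J_\lambda}$. For these $d(w\lambda)=Q_wd(\lambda)$, which proves \eqref{eq:count}.

Five modules remain. Let $Q$ and $Q^2$ be the short and long parameters. The Hecke modules $V[\mu]$ are identified from the classical weight spaces. The highest weight gives the index character, of degree $1$. The other one-dimensional modules have the value $-1$ on short generators and $Q^2$ on long ones. For the adjoint module of $B_3$, the zero weight space is the reflection representation. For the module of $C_3$ with highest weight $\epsilon_1+\epsilon_2$, it is the two-dimensional module on which the long generator acts by $Q^2$. The generic degrees are those of the groups ${}^2\!A_3$, ${}^2\!A_5$ and ${}^2\!D_4$, see \cite[Chapter 13]{Ca}.

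Put
\[
\langle m\rangle=Q^m+1,\qquad \Phi_\pm=Q^2\pm Q+1,\qquad \{m_1,\dots,m_t\}=\sum_j(Q^{m_j}+Q^{-m_j}).
\]
In the table we normalize $d(0)=1$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c|c|c|c|c}
type&$\dim V$&$\mu$&$d(\mu)$&$N_\mu$&$\deg V[\mu]$&$\sum_\mu d(\mu)\dim V[\mu]$\\ \hline
$B_2$&$5$&$\epsilon_1$&$Q^{-3}$&$\langle2\rangle\langle3\rangle$&$1$&$1+\{1,3\}$\\
&&$0$&$1$&$1$&$Q\Phi_-$&\\ \hline
$B_3$&$7$&$\epsilon_1$&$Q^{-5}$&$\langle5\rangle\Phi_+\Phi_-$&$1$&$1+\{1,3,5\}$\\
&&$0$&$1$&$1$&$Q\langle5\rangle/\langle1\rangle$&\\ \hline
$B_3$&$21$&$\epsilon_1+\epsilon_2$&$Q^{-8}$&$\langle3\rangle\langle5\rangle\Phi_+\Phi_-$&$1$&$3+\{1,2,2,3,4,4,5,6,8\}$\\
&&$\epsilon_1$&$Q^{-5}$&$\langle5\rangle\Phi_+\Phi_-$&$Q\Phi_-$&\\
&&$0$&$1$&$1$&$Q^2\Phi_+\Phi_-^2$&\\ \hline
$C_3$&$14$&$\epsilon_1+\epsilon_2$&$Q^{-5}$&$\langle3\rangle\langle4\rangle\Phi_+$&$1$&$2+\{1,1,2,3,4,5\}$\\
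&&$0$&$1$&$1$&$Q\langle4\rangle$&\\ \hline
$C_3$&$14$&$\epsilon_1+\epsilon_2+\epsilon_3$&$Q^{-6}$&$\langle2\rangle\langle3\rangle\langle4\rangle$&$1$&$2+\{1,2,2,3,4,6\}$\\
&&$\epsilon_1$&$Q^{-3}$&$\langle4\rangle\Phi_+$&$Q\Phi_-$&
\end{tabular}
\end{center}

In each block, expanding the sum of the products $d(\mu)N_\mu\deg V[\mu]$ gives the last column. This proves \eqref{eq:count}.

\end{document}
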